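\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{newTheorem}{Theorem}
\newtheorem{newcorollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scJ}{\mathcal{J}}
\newcommand{\scO}{\mathcal{O}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mean}{mean}

\title[About the Subspace Theorem and Chow weights]{About the Subspace Theorem, Chow weights and Levin's conjecture in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

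\begin{document}

\begin{abstract}
Levin conjectured that, for lines in general position in the projective plane, algebraic points of degree at most $\delta$ satisfy Schmidt's inequality with the constant $3\delta$ outside finitely many lines. We prove this for every number field, every finite set $S$ of places, and every $\delta$ larger than a bound that depends only on the cardinality of $S$. The constant is optimal. The main tools are two lower bounds for the Chow weights of subvarieties of a symmetric power of the plane.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $k$ be a number field and $S$ a finite non-empty set of places of $k$. Let $H_1,\dots,H_q\subset\pr^2$ be lines over $k$ in general position, i.e.\ distinct and with no three through a point. For $P\in\pr^2(\bar k)$, write $h(P)$ for the absolute logarithmic height and $m_{H_j,S}(P)$ for the proximity function. Given an integer $\delta\geq1$, one looks for a constant $c$ such that, for every $\varepsilon>0$, the inequality
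\begin{equation}\label{main}
\sum_{j=1}^q m_{H_j,S}(P)\leq (c+\varepsilon)\,h(P)
\end{equation}
holds for all $P$ with $[k(P):k]\leq\delta$ outside a finite union of lines.

For $\delta=1$ the Subspace Theorem of W.M. Schmidt \cite{Sch}, in the form due to H.P. Schlickewei, gives $c=3$. On the projective line, the corresponding problem was solved by E. Wirsing \cite{Wir}, who replaced the exponent $2$ of Roth by $2\delta$. In the plane, A. Levin \cite{Lev} conjectured that \eqref{main} holds with
$$c=3\delta.$$
No smaller constant works for all arrangements (cf.\ \cite[Example 7.2]{Lev}). Indeed, choose $2\delta$ rational points on a smooth conic, and take the tangent line and a general second line through each of them. Let $\varphi$ be a function of degree $\delta$ on the conic having these points as its zeros and poles. If $S$ contains the archimedean places and $|S|\geq2$, the preimages by $\varphi$ of the $S$-units are infinitely many points of degree at most $\delta$, and for them the left side of \eqref{main} is at least $3\delta h(P)-O(1)$.

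The usual approach views a point of degree $\delta$ as a rational point of $\Sym^\delta\pr^2$, where the lines define divisors in general position. The difficulty is that these rational points may accumulate on an arbitrary subvariety $Y$, on which the divisors are only in subgeneral position. In this way Levin \cite{Lev} obtained a constant of order $\delta^2$, and the constant $15/2$ for $\delta=2$. Subgeneral position has been studied since the work of E.I. Nochka and of M. Ru and P.-M. Wong \cite{RW} on hyperplanes. For divisors, see the paper of G. Heier and Levin \cite{HL} and the recent preprint \cite{NC}. However, even the optimal constant of Nochka only leads to $c=4\delta$, which is also the value stated in a preprint of G. Zhao \cite{Zha}. To our knowledge this is the best value in the literature for large $\delta$.

We prove here that \emph{Levin's conjecture holds for all $\delta\geq\delta_0(|S|)$} (Theorem \ref{levin}). The bound $\delta_0$ is effectively computable, and it depends neither on $k$ nor on the lines or their number. Thus, once $S$ is given, only finitely many degrees are left. Our argument does not cover those degrees.

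Each conjugate of $P$ is close to at most two lines at a given place, so the left side of \eqref{main} splits asymptotically as $(\alpha+\beta)h(P)$, where $\alpha$ comes from the nearest lines and $\beta$ from the second nearest. Suppose that the points are Zariski dense in the plane and that $\alpha+\beta>3\delta$. We first show that the dimension of $Y$ is then bounded in terms of $|S|$ (Theorem \ref{dimension}). Next we establish a lower bound for Chow weights with a remainder term, which is uniform in $\delta$ in each dimension (Theorem \ref{uniform}). It gives $\alpha\leq3\delta$ and, together with an estimate on the plane itself, $\beta\leq C(3\delta-\alpha)/\sqrt\delta$. This is a contradiction for large $\delta$. Points lying on a curve are treated in Section \ref{nondense}.

\section{Points of bounded degree}\label{points}

This section recalls the form of the Subspace Theorem that we need and translates it into an inequality for valuations. We normalize the absolute values $\|\cdot\|_v$ of $k$ so that the product formula holds and heights are absolute, and we extend each of them to $\bar k$. The norm of a vector is the maximum over its coordinates. Let $\ell_j$ be a linear form over $k$ defining $H_j$. Adding lines if necessary, we assume $q\geq3$. If $P$ has degree $\delta$ over $k$, choose its coordinates in $k(P)$ and let $P_1,\dots,P_\delta$ be the conjugate vectors. Then
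$$h(P)=\frac1\delta\sum_{v}\sum_{i}\log\|P_i\|_v,\qquad
m_{H_j,S}(P)=\frac1\delta\sum_{v\in S}\sum_{i}\log\frac{\|P_i\|_v}{\|\ell_j(P_i)\|_v}.$$

Our only Diophantine input is the Absolute Parametric Subspace Theorem.

\begin{theorem}[{\cite{ES}, see also \cite[Theorem 2.1]{EF13}}]\label{subspace}
Let $m\geq2$. For $v\in S$, let $L_{v,1},\dots,L_{v,m}$ be independent linear forms in $m$ variables over $k$, and let $c_{v,1},\dots,c_{v,m}$ be real numbers with sum zero. For $T\geq1$ and $x\in E^m$, where $E/k$ is finite, put
$$H_T(x)^{[E:k]}=\prod_{\iota}\Big(\prod_{v\in S}\max_l\|L_{v,l}(\iota x)\|_vT^{-c_{v,l}}\prod_{v\notin S}\|\iota x\|_v\Big),$$
where $\iota$ runs over the $k$-embeddings of $E$ in $\bar k$. For every $\varepsilon>0$ there are $T_0$ and finitely many proper subspaces of $\bar k^m$ whose union contains all $x$ such that $H_T(x)\leq T^{-\varepsilon}$ for some $T\geq T_0$.
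\end{theorem}

\begin{definition}[Generic sequence]
Let $X\subset\pr^2$ be the plane or a geometrically irreducible curve over $k$ other than a line. A \emph{generic sequence of degree $\delta$} in $X$ is a sequence of points of $X(\bar k)$, of degree exactly $\delta$ over $k$, such that each proper closed subset of $X_{\bar k}$ contains only finitely many terms.
\end{definition}

We denote by $P$ the general term of such a sequence, and all limits are taken along it. By Northcott's theorem, $T:=\exp(\delta h(P))$ tends to infinity. Let $R=\bigoplus R_N$ be the homogeneous coordinate ring of $X$ over $k$. For $v\in S$, $1\leq i\leq\delta$ and $0\neq Q\in R_N$, set
$$w_{v,i}(Q)=\lim\frac{1}{\log T}\log\frac{\|P_i\|_v^N}{\|Q(P_i)\|_v}.$$
The quantities under the limit are at least $-o(1)$, and their sum over $v$ and $i$ is at most $N+o(1)$ by the product formula. Since $R$ is countable, all the limits exist along a subsequence, and \emph{we always assume that this subsequence has been taken}. Then $w_{v,i}\geq0$ and
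\begin{equation}\label{liouville}
\sum_{v\in S}W_v(Q)\leq\deg Q,\qquad\text{where }W_v:=\sum_{i=1}^\delta w_{v,i}.
\end{equation}
Each $w=w_{v,i}$ is a valuation: it vanishes on $k^*$, it is additive on products, and $w(Q+Q')\geq\min(w(Q),w(Q'))$ in each degree. It also vanishes on at least one coordinate. Our task is to bound the \emph{exponent} of the sequence,
$$\tau:=\lim\frac{\sum_jm_{H_j,S}(P)}{h(P)}=\sum_{v\in S}\sum_{j=1}^qW_v(\ell_j).$$

By a \emph{filtration} on $R_N$ we mean a function $w:R_N\setminus\{0\}\to\R$ such that each set $\{w\geq t\}\cup\{0\}$ is a subspace. A basis is adapted to $w$ if it contains a basis of each of these subspaces. We write $\mean(w)$ for the average of $w$ over an adapted basis; it is the largest average of $w$ over a basis. Any two filtrations have a common adapted basis. Such filtrations are a standard tool in the subject, see \cite{FW,CZ,Aut,RV}. The next quantity is a finite dimensional version of the energy of a measure in the sense of S. Boucksom and M. Jonsson \cite{BJ}.

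\begin{definition}[Energy]
For filtrations $\mathbf w=(w_1,\dots,w_\delta)$ on $R_N$, let
$$E_N(\mathbf w)=\sup_{s\in\R^\delta}\Big(\delta\,\mean\big(\min_i(w_i+s_i)\big)-\sum_is_i\Big).$$
\end{definition}

\begin{proposition}\label{energy}
For a generic sequence and $N\geq1$, the tuples $\mathbf w_v=(w_{v,i})_i$ satisfy $\sum_{v\in S}E_N(\mathbf w_v)\leq N$.
\end{proposition}

\begin{proof}
Fix real numbers $s_{v,i}$, put $\Phi_v=\min_i(w_{v,i}+s_{v,i})$, and choose a basis $(Q_{v,l})_l$ adapted to $\Phi_v$. Let $x$ be the vector of the values at $P$ of a monomial basis of $R_N$. Define $L_{v,l}$ by expanding $Q_{v,l}$ in this basis, and put $c_{v,l}=\mean(\Phi_v)-\Phi_v(Q_{v,l})$. Then
$$\|Q_{v,l}(P_i)\|_v\,T^{-c_{v,l}}\leq\|P_i\|_v^N\,T^{s_{v,i}-\mean(\Phi_v)+o(1)}.$$
Consequently $H_T(x)^\delta\leq T^{N-\kappa+o(1)}$ with $\kappa=\sum_v(\delta\mean(\Phi_v)-\sum_is_{v,i})$. If $\kappa>N$, Theorem \ref{subspace} puts all but finitely many terms of the sequence in a proper closed subset of $X_{\bar k}$, which is excluded.
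\end{proof}

\begin{lemma}\label{superadd}
The energy is monotone and positively homogeneous. If $w_i\geq w_i'+w_i''$ for all $i$, then $E_N(\mathbf w)\geq E_N(\mathbf w')+E_N(\mathbf w'')$. Moreover, for all $t_1,\dots,t_\delta\geq0$,
\begin{equation}\label{lowerenergy}
E_N(\mathbf w)\geq\sum_it_i-\frac{\delta}{\dim R_N}\int_0^\infty\codim\bigcap_i\{w_i\geq t_i-u\}\,du.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, average the inequality
$$\min_i(w_i+s_i'+s_i'')\geq\min_i(w_i'+s_i')+\min_i(w_i''+s_i'')$$
over a basis adapted to both filtrations on the right. For \eqref{lowerenergy}, take $s_i=-t_i$ and bound $\min_i(w_i-t_i)$ from below by its minimum with $0$.
\end{proof}

\section{Relationship with Chow weights}\label{chow}

\subsection{Chow weights in the symmetric power}

Chow weights go back to D. Mumford \cite{Mum}, and their use with the Subspace Theorem is due to J.-H. Evertse and R.G. Ferretti \cite{EF02}. We define them through Hilbert functions and prove the few properties that we need.

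Let $\scA_N$ be the space of polynomials over $\bar k$ in $\delta$ triples of variables $x_1,\dots,x_\delta$ which are homogeneous of degree $N$ in each triple and symmetric in the triples. Then $\scA=\bigoplus\scA_N$ is finitely generated and $\operatorname{Proj}\scA=\Sym^\delta\pr^2$. A ternary form $Q$ of degree $N$ has a \emph{norm} $\Nm Q=\prod_iQ(x_i)\in\scA_N$. The norms of linear forms have no common zero, so $\scA$ is finite over the subalgebra generated by $\scA_1$.

In what follows, $Z$ is an irreducible closed subvariety of $\Sym^\delta\pr^2$ over $\bar k$, and $z$ is its dimension. Its graded coordinate ring $\scA(Z)$ satisfies $\dim\scA(Z)_N\sim\deg Z\cdot N^z/z!$. Let $B(Z)$ be the set of $j$ such that $\Nm\ell_j$ vanishes on $Z$. We have
\begin{equation}\label{position}
|B(Z)|\leq2\delta-z.
\end{equation}
To see this, take a component of the preimage of $Z$ in $(\pr^2)^\delta$ that dominates $Z$. For $j\in B(Z)$, one of its $\delta$ projections lies in $H_j$. A projection that lies in $r$ of the lines has $r\leq2$ and dimension at most $2-r$.

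\begin{definition}[Weighted system, Chow weight]
A \emph{weighted system} $\sigma$ is a set of pairs $(G,c)$, where $G\in\scA$ is homogeneous of positive degree and $c\geq0$, such that the \emph{slopes} $c/\deg G$ are bounded. Let $I_t\subset\scA$ be the ideal generated by the products $G_1\cdots G_r$ with $(G_a,c_a)\in\sigma$ and $\sum c_a\geq t$, so that $I_t=\scA$ for $t\leq 0$. For a finite graded $\scA$-module $M$, put $\omega_N(M)=\int_0^\infty\dim(I_tM)_N\,dt$. The \emph{normalized Chow weight} of $Z$ is
$$e_Z(\sigma)=\liminf_{N\to\infty}\frac{(z+1)!\;\omega_N(\scA(Z))}{\deg Z\cdot N^{z+1}}.$$
\end{definition}

This number does not decrease when we add pairs or increase the weights. It is multiplied by $\lambda\geq0$ when all the weights are. Pairs of weight zero, and pairs such that $G$ vanishes on $Z$, have no effect on it.

\begin{lemma}\label{cut}
Let $\rho$ be the supremum of the slopes of the members of $\sigma$ that do not vanish on $Z$, with $\rho=0$ if there are none. Then
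\begin{equation}\label{trivial}
\rho\leq e_Z(\sigma)\leq(z+1)\rho.
\end{equation}
Suppose that $z\geq1$ and that $G$ does not vanish on $Z$, and let $Z_l$ be the components of $Z\cap\{G=0\}$. There are $p_l>0$ with $\sum p_l=1$, depending only on $Z$ and $G$, such that for every $\sigma$ containing a pair $(G,c)$,
\begin{equation}\label{cutting}
e_Z(\sigma)\geq\frac{c}{\deg G}+\sum_lp_l\,e_{Z_l}(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Put $g=\deg G$ and $M=\scA(Z)/(G)$. Multiplication by $G$ is injective on $\scA(Z)$ and sends $I_{t-c}$ into $I_t$. Hence
$$\omega_N(\scA(Z))\geq\omega_{N-g}(\scA(Z))+c\dim\scA(Z)_{N-g}+\omega_N(M).$$
Take a graded prime filtration of $M$, and let $m_l$ be the number of its factors that are shifts of $\scA(Z_l)$. Comparing Hilbert polynomials gives $\sum m_l\deg Z_l=g\deg Z$. Also $\omega_N(M)$ is at least the sum of the $\omega_N$ of the factors. Therefore
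$$\omega_N(\scA(Z))-\omega_{N-g}(\scA(Z))\geq\Big(c\deg Z+\sum_lm_l\deg Z_l\;e_{Z_l}(\sigma)-o(1)\Big)\frac{N^z}{z!}.$$
Summing over $N,N-g,\dots$ gives \eqref{cutting} with $p_l=m_l\deg Z_l/(g\deg Z)$.

The upper bound in \eqref{trivial} holds because $(I_t\scA(Z))_N=0$ for $t>\rho N$. The lower bound follows from \eqref{cutting} when $z\geq1$. When $z=0$, it holds because $\scA(Z)_N$ is spanned by a multiple of $G^{\lfloor N/g\rfloor}$ for any $G$ of degree $g$ that does not vanish on $Z$.
\end{proof}

Consider now a generic sequence of degree $\delta$ in $\pr^2$. The cycles $P_1+\dots+P_\delta$ are $k$-points of $\Sym^\delta\pr^2$. Choose a minimal closed subset $Y$ containing infinitely many terms, and keep only these terms. Then $Y$ is irreducible, defined over $k$, of dimension $n\geq1$, and each proper closed subset of $Y$ contains finitely many terms. No norm of a non-zero form vanishes on $Y$, so $B(Y)=\emptyset$. For $v\in S$, let $\sigma_v$ consist of the pairs $(\Nm Q,W_v(Q))$, where $Q$ runs over the non-constant forms over $k$. Its slopes are at most $1$ by \eqref{liouville}.

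\begin{proposition}[cf.\ \cite{EF02}]\label{chowineq}
We have $\sum_{v\in S}e_Y(\sigma_v)\leq n+1$.
\end{proposition}

\begin{proof}
Fix a large $N$. The ideals $I_t$ of $\sigma_v$ define a filtration $\Phi_v$ on $\scA(Y)_N$, which is defined over $k$ and has mean $\omega_N(\scA(Y))/\dim\scA(Y)_N$. By the definition of $W_v$, every non-zero $G\in\scA(Y)_N$ defined over $k$ satisfies
$$\|G(P_1,\dots,P_\delta)\|_v\leq T^{-\Phi_v(G)+o(1)}\prod_i\|P_i\|_v^N.$$
Let $x$ be the $k$-rational vector of the values at $(P_1,\dots,P_\delta)$ of a basis of $\scA(Y)_N$ defined over $k$. With adapted bases and exponents chosen as in the proof of Proposition \ref{energy}, we get $H_T(x)\leq T^{N-\sum_v\mean(\Phi_v)+o(1)}$. Theorem \ref{subspace} and the choice of $Y$ force $\sum_v\mean(\Phi_v)\leq N$. Multiply by $(n+1)/N$ and let $N\to\infty$.
\end{proof}

\subsection{Chow weights and the dimension of $Y$}

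The goal of this subsection is the following statement.

\begin{newTheorem}\label{dimension}
Assume $\delta>128|S|$. If a generic sequence of degree $\delta$ in $\pr^2$ has exponent $\tau>3\delta$, then $\dim Y\leq768|S|+5$.
\end{newTheorem}

We need some notation for vectors $c\in\R_{\geq0}^q$. We write $|c|$ for the sum of the entries, $\|c\|$ for the largest entry, and $c\leq\Lambda$ when $\|c\|\leq\Lambda$. We denote by $c^Z$ the vector obtained from $c$ by replacing with $0$ the entries indexed by $B(Z)$.

Inequality \eqref{cutting} is most useful when a single $G$ has a large weight in total over all the places. The next lemma creates this situation.

\begin{lemma}\label{vertices}
Let $(c_v)$ be a finite non-empty family in $\R^q_{\geq0}$ with $\sum c_v\leq\Lambda$, where $\Lambda>0$, and let $\varphi_v>0$. There are finitely many families $(\lambda_v^g)_v$ of non-negative numbers, and numbers $\Lambda_g>0$, such that
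$$\sum_g\lambda_v^g=1,\qquad\sum_g\Lambda_g=\Lambda,\qquad\sum_v\lambda^g_vc_v\leq\Lambda_g,\qquad\sum_v\lambda_v^g\varphi_v=\frac{\Lambda_g}{\Lambda}\sum_v\varphi_v,$$
and such that for each $g$, either an entry of $\sum_v\lambda_v^gc_v$ equals $\Lambda_g$, or only one of the $\lambda_v^g$ is non-zero.
\end{lemma}

\begin{proof}
The point $(1,\dots,1)$ lies in the compact polytope defined by $\lambda_v\geq0$, $\sum\lambda_v\varphi_v=\sum\varphi_v$ and $\sum\lambda_vc_v\leq\Lambda$. Write it as a convex combination of vertices, with coefficients $\Lambda_g/\Lambda$, and let $\lambda^g$ be the terms of this combination. A vertex at which all the entries of $\sum\lambda_vc_v$ are less than $\Lambda$ is a vertex of the simplex defined by the other conditions.
\end{proof}

\begin{definition}[Admissible triple]
Let $\sigma$ be a weighted system, $c\in\R^q_{\geq0}$ and $s\geq0$. We call $(\sigma,c,s)$ \emph{admissible} if
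\begin{itemize}
\item $\sigma$ contains the pairs $(\Nm\ell_j,c_j)$, and
\item for every $Z$ with $|c^Z|>s$, some member of $\sigma$ does not vanish on $Z$ and has slope at least $(|c^Z|-s)/\delta$.
\end{itemize}
\end{definition}

Admissibility is preserved when the weights, $c$ and $s$ are multiplied by the same non-negative number. The following inequality is of the same nature as Nochka's (compare \cite{RW,HL}). The parameter $r$ will produce a gain when the dimension is large.

\begin{lemma}\label{nochka}
Let $0\leq r<\delta$ and put $\kappa_i=\min(1,(\delta-r+i)/\delta)$. Consider finitely many admissible triples $(\sigma_v,c_v,s_v)$ and $\Lambda>0$ such that
$$\sum_vc_v^Z\leq\Lambda,\qquad\sum_v(|c_v^Z|-s_v)_+\geq(3\delta-r-|B(Z)|)\Lambda.$$
Then $\sum_ve_Z(\sigma_v)\geq(\kappa_0+\dots+\kappa_z)\Lambda$.
\end{lemma}

\begin{proof}
Put $\varphi_v=(|c_v^Z|-s_v)_+$ and discard the triples with $\varphi_v=0$. By \eqref{position}, $\sum\varphi_v\geq(\delta-r+z)\Lambda>0$. Apply Lemma \ref{vertices} to the vectors $c_v^Z$. Each of the resulting families of rescaled triples satisfies the hypotheses with $\Lambda_g$, and the conclusion is additive in $g$. We may thus assume that the $j$-th entry of $\sum c_v^Z$ equals $\Lambda$ for some $j$, or that there is only one triple.

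In the first case let $G=\Nm\ell_j$. In the second, let $G$ be the member provided by admissibility. In both cases $G$ does not vanish on $Z$, and its slopes in the systems $\sigma_v$ add up to at least $\kappa_z\Lambda$. For $z=0$ we conclude by \eqref{trivial}.

For $z\geq1$, let $Z_l$ be a component of $Z\cap\{G=0\}$. Passing from $Z$ to $Z_l$ decreases $\sum\varphi_v$ by at most $|B(Z_l)\setminus B(Z)|\,\Lambda$. So the hypotheses hold on $Z_l$, and we conclude by \eqref{cutting} and induction on $z$.
\end{proof}

It remains to check that the systems attached to a generic sequence in $\pr^2$ are admissible. Any three of the $\ell_j$ form a basis of the linear forms, so $w_{v,i}$ is positive on at most two of them. Choose distinct indices $j(v,i)$ and $j'(v,i)$ such that
\begin{equation}\label{ab}
a_{v,i}:=w_{v,i}(\ell_{j(v,i)})\;\geq\;b_{v,i}:=w_{v,i}(\ell_{j'(v,i)})
\end{equation}
and $w_{v,i}(\ell_j)=0$ for all other $j$. Let $p_{v,i}$ be the intersection point of these two lines.

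\begin{lemma}\label{moving}
Let $v\in S$ and $c_v=(W_v(\ell_j))_j$. Then $(\sigma_v,c_v,64)$ is admissible.
\end{lemma}

\begin{proof}
We drop $v$ from the notation. Suppose that $|c^Z|>64$, and put $\rho=\|c^Z\|\in(0,1]$. Let $I$ be the set of $i$ such that $a_i>\rho/2$, $b_i>0$, and neither $j(i)$ nor $j'(i)$ belongs to $B(Z)$. Put $b=\sum_{i\in I}b_i$. An index $i\notin I$ contributes at most $\rho$ to $|c^Z|$, and for $i\in I$ we have $b_i\leq a_i\leq\rho$. Hence
$$|c^Z|\leq\delta\rho+b\leq2\delta\rho.$$
If $b\leq64$, the norm of a line of weight $\rho$ outside $B(Z)$ is the required member.

Assume $b>64$. Choose a point of $Z$ at which no $\Nm\ell_j$ with $j\notin B(Z)$ vanishes. The support $\Sigma\subset\pr^2$ of this cycle contains none of the $p_i$, $i\in I$. It is enough to find a non-constant form $Q$ over $k$ which has no zero on $\Sigma$ and satisfies $W(Q)\geq2\rho\deg Q$.

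Put $t=4\rho/b$. For a large $N$, let $V$ be the space of forms $Q$ of degree $N$ over $k$ such that $w_i(Q)\geq tNb_i$ for all $i\in I$. Using monomials in a coordinate system that contains $\ell_{j(i)}$ and $\ell_{j'(i)}$, we see that the $i$-th condition has codimension at most
$$\#\{(x,y)\in\mathbb Z_{\geq0}^2:\ a_ix+b_iy<tNb_i\}=\frac{t^2N^2b_i}{2a_i}+O(N).$$
These numbers add up to at most $16\rho N^2/b+O(N)$. So
$$\dim V\geq(1-\rho/2)\,N^2/2-O(N).$$
Let $Q_0$ be the greatest common divisor of $V$. Comparing $\dim V$ with the dimension of the space of multiples of $Q_0$, we get $\deg Q_0<\rho N$ for large $N$. Then \eqref{liouville} gives $W(Q_0)\leq\rho N$. Choose two coprime forms $Q_1,Q_2\in Q_0^{-1}V$, and let $N'\in[1,N]$ be their degree. For $i\in I$, both have valuation $w_i$ at least $\nu_i:=tNb_i-w_i(Q_0)$, and
$$\sum_{i\in I}\nu_i\geq4\rho N-\rho N=3\rho N.$$

The forms $Q_1,Q_2$ may still have common zeros on $\Sigma$. We remove them, in the spirit of Zariski's theorem on isolated base points \cite{Zar}. Let $\scJ$ be the ideal sheaf of $(Q_1,Q_2)^2$ and $\Gamma$ the finite scheme that it defines. The resolution
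$$0\to\scO(-3N')^{2}\to\scO(-2N')^{3}\to\scJ\to0$$
gives $H^1(\scJ(3N'))=0$. Thus forms of degree $3N'$ surject onto $H^0(\scO_\Gamma(3N'))$. Let $U$ be the space of forms of degree $3N'$ whose germs at the $p_i$, $i\in I$, lie in $\scJ$. It has no base point apart from the $p_i$. On $\Gamma$ this follows from the surjectivity, and off $\Gamma$ from $Q_1^3,Q_2^3\in U$. As $U$ is defined over the infinite field $k$, it contains a form $Q$ over $k$ with no zero on $\Sigma$.

For $i\in I$ there is a form $G$ over $k$ with $G(p_i)\neq0$ and $GQ\in(Q_1,Q_2)^2$. Since $w_i$ is positive on the ideal of $p_i$ and vanishes on some linear form, $w_i(G)=0$. Hence $w_i(Q)\geq2\nu_i$, and $W(Q)\geq6\rho N\geq2\rho\deg Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Put $s=64|S|$, $r=2s$ and $\Lambda=1+s/(3\delta)\leq2$. The triples of Lemma \ref{moving} satisfy $\sum c_v\leq1\leq\Lambda$ by \eqref{liouville}, and
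$$\sum_v(|c_v|-64)_+\geq\tau-s\geq3\delta-s\geq(3\delta-r)\Lambda.$$
Proposition \ref{chowineq} and Lemma \ref{nochka}, applied with $Z=Y$, give
$$n+1\geq\Lambda\Big(n+1-\frac{r(r+1)}{2\delta}\Big)\geq n+1+\frac{(n+1)s}{3\delta}-\frac{2s(2s+1)}{\delta}.$$
This means that $n+1\leq12s+6$.
\end{proof}

\section{Uniform estimates for Chow weights}\label{stability}

\subsection{Definitions}

We call a vector with non-negative entries \emph{sparse} if at most $\delta$ of its entries are non-zero. We now introduce two quantities that measure how far a sparse vector is from having exactly $\delta$ equal non-zero entries.

\begin{definition}
For a sparse vector $c$, let $\theta_c(t)=\delta^{-1}\#\{j:c_j>t\}$ and
\begin{gather*}
\mu(c)=\frac{|c|}{\delta}=\int_0^\infty\theta_c\,dt,\qquad D(c)=\int_0^\infty\theta_c(1-\theta_c)\,dt,\\
F(c)=D(c)+(1-\theta_c(0))\|c\|.
\end{gather*}
If $c\in\R^q_{\geq0}$, we write $e_Z(c)$ for the Chow weight of the system $\{(\Nm\ell_j,c_j)\}_j$.
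\end{definition}

All these functions are positively homogeneous, and $e_Z(c)=e_Z(c^Z)$. Since $\theta_c$ is non-increasing and $\theta(1-\theta)$ is $1$-Lipschitz on $[0,1]$, we have
\begin{equation}\label{basic}
\begin{gathered}
(1-\theta_c(0))\mu(c)\leq D(c)\leq\|c\|,\qquad F(c)\leq2\|c\|,\\
|D(c)-D(c')|\leq\frac1\delta\sum_j|c_j-c_j'|.
\end{gathered}
\end{equation}
If $c=c'+c''$ is sparse and $c',c''$ have disjoint supports, then
\begin{equation}\label{split}
\mu(c'')\leq(1-\theta_{c'}(0))\|c\|,\qquad\|c'\|\,D(c)\leq\|c\|\,F(c').
\end{equation}
The first inequality holds because $c''$ has at most $\delta(1-\theta_{c'}(0))$ non-zero entries. The second follows from it and from $D(c)\leq D(c')+\mu(c'')$.

By a \emph{padding of size} $\Delta$ we mean the following operation, relative to given $Z$ and $\Lambda>0$. Write $\Delta$ as a finite sum of numbers in $(0,\Lambda]$. For each of them, add $\delta$ general lines to the arrangement, and add to the family under consideration the vector that takes this value on the new lines and vanishes elsewhere. General position and $B(Z)$ are preserved. The new vectors are sparse and satisfy $\|c\|=\mu(c)$. Their total $\mu$ is $\Delta$, and their total Chow weight on $Z$ is at most $(z+1)\Delta$ by \eqref{trivial}.

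\subsection{A lower bound with a remainder term}

The following result is purely geometric. What matters is that its constant does not depend on $\delta$.

\begin{newTheorem}\label{uniform}
For each $z\geq0$ there is an effectively computable $\gamma_z\in(0,1]$, depending only on $z$, with the following property. Consider any $\delta$, any lines in general position over $\bar k$, and any $Z\subset\Sym^\delta\pr^2$ of dimension $z$. Let $(c_v)$ be a finite family of sparse vectors vanishing on $B(Z)$, and let $\Lambda>0$, $\Delta\geq0$ satisfy
\begin{equation}\label{hyp}
\sum_vc_v\leq\Lambda,\qquad\sum_v\mu(c_v)+\Delta\geq\Big(3-\frac{|B(Z)|}{\delta}\Big)\Lambda.
\end{equation}
Then
$$\sum_ve_Z(c_v)\geq(z+1)(\Lambda-\Delta)+\gamma_z\sum_vF(c_v).$$
\end{newTheorem}

\begin{proof}
Zero vectors are discarded whenever they appear. If $z=0$, then $e_Z(c_v)=\|c_v\|$, and $\sum\mu(c_v)\geq\Lambda-\Delta$ by \eqref{position}. Since
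$$\|c\|-\mu(c)=\int_0^{\|c\|}(1-\theta_c)\,dt\geq\tfrac12F(c),$$
we can take $\gamma_0=1/2$. Let now $z\geq1$, assume the result in dimension $z-1$, and put $\gamma=\gamma_{z-1}$ and $L=2(z+1)$.

\emph{Step 1: a reduction.} It suffices to find $C\geq1$, depending only on $z$, such that
\begin{equation}\label{goal}
\sum_vD(c_v)\leq C\xi,\qquad\text{where }\xi:=\sum_ve_Z(c_v)-(z+1)\Lambda,
\end{equation}
for all families with $\Delta=0$ and $\|c_v\|\leq L\mu(c_v)$.

Indeed, start from an arbitrary family. A vector with $\|c\|>L\mu(c)$ satisfies
$$e_Z(c)\geq\|c\|\geq(z+1)\mu(c)+F(c)/4.$$
Remove these vectors, and let $\Delta'$ be the sum of $\Delta$ and of their $\mu$. After a padding of size $\Delta'$, we can apply \eqref{goal}. The remaining original vectors have $F\leq(1+L)D$ by \eqref{basic}, so their total Chow weight is at least $(z+1)(\Lambda-\Delta')$ plus $1/(C(1+L))$ times their total $F$. Adding back the removed vectors gives the theorem with $\gamma_z=1/(C(1+L))$.

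\emph{Step 2: cutting by a line.} Take any family of sparse vectors that vanish on $B(Z)$ and satisfy \eqref{hyp} with $\Delta=0$. Call an index $j$ \emph{saturated} if $\sum_vc_{v,j}=\Lambda$. In that case $j\notin B(Z)$, and we let $Z_l,p_l$ be given by Lemma \ref{cut} for $G=\Nm\ell_j$. The vectors $c_v^{Z_l}$ satisfy \eqref{hyp} on $Z_l$ with $\Delta=0$, because each new index in $B(Z_l)$ removes at most $\Lambda/\delta$ from $\sum\mu(c_v)$. By induction,
\begin{equation}\label{onecut}
\sum_v\Big(c_{v,j}+\sum_lp_l\,e_{Z_l}(c_v)\Big)\geq(z+1)\Lambda+\gamma\sum_v\sum_lp_l\,F(c_v^{Z_l}).
\end{equation}
By \eqref{cutting}, the term of index $v$ on the left is at most $e_Z(c_v)$.

We also note a property of Lemma \ref{vertices} for sparse vectors with $\varphi_v=|c_v|$ and $\sum|c_v|\geq\delta\Lambda$: \emph{every} resulting family has a saturated index. For if a single sparse vector has entries at most $\Lambda_g$ and sum at least $\delta\Lambda_g$, one of its entries equals $\Lambda_g$.

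\emph{Step 3: splitting the family in two.} We turn to \eqref{goal}. Both sides are additive for the decomposition of Lemma \ref{vertices}, and $\sum|c_v|\geq\delta\Lambda$ by \eqref{position}. So we may assume that there is a saturated index. By \eqref{onecut}, $\xi\geq0$ and there is a component $Z'$ such that the vectors $c_v':=c_v^{Z'}$ satisfy
$$\sum_vF(c_v')\leq\xi/\gamma.$$
Put $B'=B(Z')$ and $c_v''=c_v-c_v'$. We distinguish two kinds of indices $v$.
\begin{itemize}
\item If $\|c_v'\|\geq\|c_v\|/(2L)$, we call $v$ \emph{outer} and put $\tilde c_v=c_v'$. By \eqref{split}, $\mu(c_v'')\leq2LF(c_v')$.
\item Otherwise we call $v$ \emph{inner} and put $\tilde c_v=c_v''$. Then $\mu(c_v'')\geq\mu(c_v)-\|c_v'\|\geq\|c_v\|/(2L)$, so \eqref{split} gives $1-\theta_{c_v'}(0)\geq1/(2L)$. Hence $\mu(c_v')\leq\|c_v'\|\leq2LF(c_v')$.
\end{itemize}
The total loss is therefore
$$\Delta_1:=\sum_v\mu(c_v-\tilde c_v)\leq2L\xi/\gamma.$$
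Apply to $(\tilde c_v)$ a padding of size $\Delta_1$, and count the new vectors as outer. We obtain a family that satisfies \eqref{hyp} with $\Delta=0$ and whose total Chow weight on $Z$ is at most
\begin{equation}\label{budget}
(z+1)\Lambda+\xi+(z+1)\Delta_1.
\end{equation}
Its inner vectors are supported in $B'\setminus B(Z)$, and its outer vectors vanish on $B'$.

\emph{Step 4: cutting by an outer line.} The entries of the inner vectors add up to at most $|B'\setminus B(Z)|\Lambda$. So those of the outer vectors add up to at least $(3\delta-|B'|)\Lambda\geq\delta\Lambda$. Apply Lemma \ref{vertices} to the outer vectors alone, and add to the $g$-th family all the inner vectors multiplied by $\Lambda_g/\Lambda$. Each family so obtained satisfies \eqref{hyp} on $Z$ with $\Lambda_g$ and $\Delta=0$. It has a saturated index $j\notin B'$, at which its inner vectors vanish.

Fix $g$, let $Z_l,p_l$ correspond to this index $j$, and let $c$ be an inner vector of the family. If $\sum p_l\|c^{Z_l}\|\geq\|c\|/(2z)$, then \eqref{split} gives
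$$\gamma\sum_lp_lF(c^{Z_l})\geq\frac{\gamma}{2z}D(c).$$
If not, \eqref{trivial} gives $\sum p_le_{Z_l}(c)\leq\|c\|/2$ and $e_Z(c)\geq\|c\|$. As $c_j=0$, we then have
$$e_Z(c)\geq c_j+\sum_lp_le_{Z_l}(c)+\frac{\gamma}{2z}D(c).$$
In either case $c$ contributes a gain of $\gamma D(c)/(2z)$ when we use \eqref{onecut} to bound the total Chow weight of the family by $(z+1)\Lambda_g$ from below. Summing over $g$ and comparing with \eqref{budget}, we get
$$\frac{\gamma}{2z}\sum_{v\text{ inner}}D(\tilde c_v)\leq\xi+(z+1)\Delta_1.$$
Finally, \eqref{basic} gives
$$\sum_vD(c_v)\leq\sum_{v\text{ inner}}D(\tilde c_v)+\sum_{v\text{ outer}}D(c_v')+\Delta_1\leq\frac{2z}{\gamma}\big(\xi+(z+1)\Delta_1\big)+\frac\xi\gamma+\Delta_1.$$
Since $\Delta_1\leq2L\xi/\gamma$, this proves \eqref{goal}.
\end{proof}

We return to a generic sequence of degree $\delta$ in $\pr^2$. With the notation \eqref{ab}, put
$$\alpha=\sum_{v,i}a_{v,i},\qquad\beta=\sum_{v,i}b_{v,i},$$
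so that $\tau=\alpha+\beta$ and $\beta\leq\alpha$. The vector $a_v=(a_{v,i})_i$ has $\delta$ entries and is thus sparse. The next lemma shows that the remainder term of Theorem \ref{uniform} is the quantity that controls $\beta$.

\begin{lemma}\label{plane}
We have $(2\sqrt\delta-2)\beta\leq3\delta-\alpha+\delta\sum_vD(a_v)$.
\end{lemma}

\begin{proof}
We first estimate the energy of two kinds of tuples. Suppose that $r$ of the $w_i$ are orders of vanishing along lines, not necessarily distinct, and that the others are zero. In \eqref{lowerenergy}, take $t_i=N/\delta$ for these $r$ indices and $t_i=0$ otherwise. The multiples of a power of the product of the $r$ linear forms show that
$$\frac{E_N}{N}\geq\frac r\delta-\delta\int_0^{1/\delta}\big(1-(1-ry)^2\big)dy-o(1)=\frac13\Big(\frac r\delta\Big)^2-o(1).$$
Suppose next that one $w_i$ is the multiplicity at a point and that the others are zero. Taking $t_i=N/\sqrt\delta$ for this index, we find
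$$\frac{E_N}{N}\geq\frac1{\sqrt\delta}-\delta\int_0^{1/\sqrt\delta}y^2dy-o(1)=\frac{2}{3\sqrt\delta}-o(1).$$

Now fix $v$. Let $u_i[a,b]$ be the monomial valuation that gives the weights $a,b,0$ to $\ell_{j(v,i)}$, $\ell_{j'(v,i)}$ and a third coordinate. We have $w_{v,i}\geq u_i[a_{v,i},b_{v,i}]$ and
$$u_i[a+a',b+b']\geq u_i[a,b]+u_i[a',b'].$$
Moreover $u_i[1,0]$ is the order along a line and $u_i[1,1]$ is the multiplicity at $p_{v,i}$. Put $d_v=(a_{v,i}-b_{v,i})_i$, and write this vector as a positive combination of the indicator vectors of its sets $\{i:d_{v,i}>t\}$. Repeated use of Lemma \ref{superadd} gives
$$\frac{E_N(\mathbf w_v)}{N}\geq\frac13\int_0^\infty\theta_{d_v}^2\,dt+\frac{2}{3\sqrt\delta}\sum_ib_{v,i}-o(1).$$
Since $0\leq\theta_{d_v}\leq\theta_{a_v}\leq1$, we also have
$$\int_0^\infty\theta_{d_v}^2\,dt\geq\int_0^\infty\theta_{a_v}^2\,dt-\frac2\delta\sum_ib_{v,i}=\mu(a_v)-D(a_v)-\frac2\delta\sum_ib_{v,i}.$$
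Sum over $v$, apply Proposition \ref{energy}, let $N\to\infty$ and multiply by $3\delta$.
\end{proof}

Theorems \ref{dimension} and \ref{uniform} now settle the Zariski dense case.

\begin{newcorollary}\label{dense}
A generic sequence of degree $\delta$ in $\pr^2$ has exponent $\tau\leq6\delta$. There is an effectively computable $\delta_1(|S|)$ such that $\tau\leq3\delta$ whenever $\delta\geq\delta_1(|S|)$.
\end{newcorollary}

\begin{proof}
Define $f_v\in\R^q_{\geq0}$ by letting $f_{v,j}$ be the sum of the $a_{v,i}$ with $j(v,i)=j$. These vectors are sparse, and $\sum|f_v|=\alpha$. As $f_{v,j}\leq W_v(\ell_j)$, inequality \eqref{liouville} and Proposition \ref{chowineq} give
$$\sum_vf_v\leq1,\qquad\sum_ve_Y(f_v)\leq n+1.$$
If we had $\alpha>3\delta$, Theorem \ref{uniform} with $\Lambda=\alpha/(3\delta)$ and $\Delta=0$ would contradict the second inequality. Hence $\eta:=3\delta-\alpha\geq0$, and $\tau\leq2\alpha\leq6\delta$. Theorem \ref{uniform} with $\Lambda=1$ and $\Delta=\eta/\delta$ then gives
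$$\delta\sum_vF(f_v)\leq\frac{n+1}{\gamma_n}\,\eta.$$

Up to reindexing, $f_v$ is obtained from $a_v$ by collecting, for each $j$, the entries with $j(v,i)=j$ at one index and replacing the others by $0$. At most $\delta(1-\theta_{f_v}(0))$ entries are replaced by $0$, and each of them is at most $\|f_v\|$. So $D(a_v)\leq2F(f_v)$ by \eqref{basic}. Lemma \ref{plane} yields
$$(2\sqrt\delta-2)\beta\leq\Big(1+\frac{2(n+1)}{\gamma_n}\Big)\eta.$$
Choose $\delta_1>128|S|$ such that $2\sqrt{\delta_1}-2\geq1+2(z+1)/\gamma_z$ for all $z\leq768|S|+5$. Suppose that $\delta\geq\delta_1$ and $\tau>3\delta$. By Theorem \ref{dimension} we have $n\leq768|S|+5$, whence $\beta\leq\eta$. But then $\tau=\alpha+\beta\leq3\delta$, a contradiction.
\end{proof}

\section{The non dense case}\label{nondense}

We still have to consider points that lie on a curve. The argument is shorter here, and its conclusion does not depend on $S$.

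\begin{proposition}\label{curve}
Let $X$ be a geometrically irreducible plane curve over $k$ of degree $e\geq2$. Assume that the points of its normalization $\tilde X$ lying over the lines $H_j$ are $k$-rational. If $\delta\geq2$, a generic sequence in $X$ of degree $d\leq\delta$ has exponent $\tau\leq3\delta$.
\end{proposition}

\begin{proof}
Each $w_{v,i}$ induces a valuation of $k(X)$ which is trivial on $k$, and its minimum on the coordinates is $0$. Thus $w_{v,i}=t_{v,i}\ord_{x_{v,i}}$ for some $t_{v,i}\geq0$ and some closed point $x_{v,i}$ of $\tilde X$. For $x\in\tilde X(k)$, let $y_x$ be the sum of the $t_{v,i}$ with $x_{v,i}=x$.

Consider a $d$-tuple made of $\ord_x$ and zeros. We have $\dim R_N=eN+O(1)$, and $\{\ord_x\geq u\}$ has codimension at most $u+1$. Inequality \eqref{lowerenergy}, with threshold $eN/d$, shows that the energy of this tuple is at least $eN/(2d)-O(1)$. Lemma \ref{superadd} and Proposition \ref{energy} then give Wirsing's inequality on $\tilde X$,
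\begin{equation}\label{wirsing}
\sum_xy_x\leq\frac{2d}{e}\leq\frac{2\delta}{e}.
\end{equation}

Let $0<o_1(x)<o_2(x)\leq e$ be the non-zero orders of vanishing at $x$ of linear forms, and put $o(x)=o_1(x)+o_2(x)$. At most two of the lines pass through the image of $x$, and they are distinct. Hence $\tau\leq\sum_xo(x)y_x$. For $x\neq x'$, take a basis of linear forms adapted to both $\ord_x$ and $\ord_{x'}$. Each of its three members has $e$ zeros on $\tilde X$, so
$$o(x)+o(x')\leq3e.$$

If $o(x)\leq3e/2$ for all $x$, then \eqref{wirsing} gives $\tau\leq3\delta$. Otherwise $o(x_0)=3e/2+u$ for some $x_0$ and $0<u\leq e/2$, and $o(x)\leq3e/2-u$ for all other $x$. Applying \eqref{liouville} to a linear form of order $o_2(x_0)\geq3e/4$, we get $y_{x_0}\leq4/(3e)\leq\delta/e$. Therefore
$$\tau\leq\Big(\frac{3e}2-u\Big)\frac{2\delta}{e}+2u\,y_{x_0}\leq3\delta.\qedhere$$
\end{proof}

We arrive at the result announced in Section \ref{intro}.

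\begin{newTheorem}\label{levin}
For each $s\geq1$ there is an effectively computable $\delta_0(s)$ with the following property. Let $k$ be a number field, $S$ a set of $s$ places of $k$, and $H_1,\dots,H_q\subset\pr^2$ lines over $k$ in general position. For all $\delta\geq\delta_0(s)$ and $\varepsilon>0$, there is a finite union of lines outside of which every $P\in\pr^2(\bar k)$ with $[k(P):k]\leq\delta$ satisfies
$$\sum_{j=1}^qm_{H_j,S}(P)\leq(3\delta+\varepsilon)\,h(P).$$
\end{newTheorem}

\begin{proof}
Take $\delta_0=2\delta_1$. Let $\Sigma$ be the set of points of degree at most $\delta$, outside the $H_j$, for which the inequality fails. Suppose that $\Sigma$ is not contained in finitely many lines. Its Zariski closure then has a component $X$ which is either $\pr^2$ or a curve of degree at least $2$.

In the second case, replace $k$ by a finite extension over which $X$ satisfies the assumptions of Proposition \ref{curve}, and $S$ by the set of places above it. This does not change the heights or the proximity functions, and it does not increase the degrees.

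Since $X_{\bar k}$ has countably many closed subsets, $\Sigma$ contains in both cases a generic sequence in $X$ of some degree $d\leq\delta$. Its exponent is at least $3\delta+\varepsilon$. If $X$ is a curve, this contradicts Proposition \ref{curve}. If $X=\pr^2$, it contradicts Corollary \ref{dense}, which gives $\tau\leq6d\leq3\delta$ when $d\leq\delta/2$, and $\tau\leq3d\leq3\delta$ when $d>\delta/2$.
\end{proof}

\begin{remark}
The cardinality of $S$ enters only through the loss of $64$ per place in Lemma \ref{moving}. We have not been able to remove this dependence. The value of $\delta_0$ given by the proof is very large, since $\gamma_z$ is roughly squared at each step of the induction.
\end{remark}

\end{document}
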